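# Critical points in an algebra of elementary embeddings and $n$-huge cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $j$ be a nontrivial elementary embedding from $V_\lambda$ to itself, with critical sequence $\kappa_0,\kappa_1,\dots$, and let $F(n)$ be the number of critical points below $\kappa_n$ in the algebra generated by $j$. Dougherty showed that $F$ outgrows the primitive recursive functions, and Qi showed that it outgrows the provably total functions of Peano arithmetic.

We place each individual value of $F$, from $F(4)$ on, in the hierarchy of $n$-huge cardinals. For every $n\ge2$, the number $F(n+2)$ exceeds the running time of every Turing machine which can be proved to halt from an $n$-huge cardinal, even by a proof of more than Ackermannian length. The index $n$ is best possible, because an $(n+1)$-huge cardinal gives a short proof that $F(n+2)$ is finite. In particular, the existence of a Laver table whose first row has period $32$ has a feasible proof from a $3$-huge cardinal, but none from a $2$-huge cardinal.

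## 1. Introduction

Suppose that $\lambda$ is a limit ordinal and $j\colon V_\lambda\to V_\lambda$ is a nontrivial elementary embedding. Two such embeddings $a,b$ can be composed, and $a$ can also be applied to $b$, by the formula $a(b)=\bigcup_{\alpha<\lambda}a(b\restriction V_\alpha)$. Let $\mathcal P_j$ be the closure of $\{j\}$ under these operations. Write $\operatorname{cr}(e)$ for the critical point of $e$, and let $\kappa_0=\operatorname{cr}(j)$ and $\kappa_{n+1}=j(\kappa_n)$. We are concerned with the number $F(n)$ of critical points of members of $\mathcal P_j$ which lie below $\kappa_n$.

Laver and Steel [8] proved that $F(n)$ is finite. It can be computed from the Laver tables, where the table $A_m$ is the unique left distributive operation on $\{1,\dots,2^m\}$ satisfying $a*1\equiv a+1\pmod{2^m}$. Put $j^{[0]}=j$ and $j^{[n+1]}=j(j^{[n]})$. Then $F(n)$ is the largest $m$ such that the term $j^{[n]}$, with $j$ set to $1$, has value $2^m$ in $A_m$ (see [5, 6]). So "$F(n)$ is finite" is a statement of arithmetic, meaningful without large cardinals. The first four values of $F$ are $0,1,2,4$, and $A_{F(4)+1}$ is the first table whose first row has period $32$.

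Define the fast-growing hierarchy by $F_0(x)=x+1$, $F_{\alpha+1}(0)=F_\alpha(1)$, $F_{\alpha+1}(x+1)=F_\alpha(F_{\alpha+1}(x))$, and $F_\omega(x)=F_x(x)$. Dougherty [4] proved that $F$ dominates every primitive recursive function, with the estimates $F(n)>F_{\omega+1}(\lfloor\log_3n\rfloor-1)$ and $F(4)>F_9(F_8(F_8(254)))$. Qi [9] proved that $F$ dominates every provably total function of Peano arithmetic, and gave much larger lower bounds for $F(4)$. In the other direction, Dougherty [5] remarks that a $4$-huge cardinal is enough to prove that $F(4)$ is finite.

Recall that a cardinal $\kappa$ is *$n$-huge* if it is the critical point of an elementary embedding $i\colon V\to M$, where $M$ is transitive and closed under sequences of length $i^n(\kappa)$. Let $H_n$ be the theory ZFC + "there is an $n$-huge cardinal," in any of the usual proof calculi. Let $R_n(\ell)$ be the largest running time of a Turing machine, started on a blank tape, whose halting has a proof in $H_n$ with at most $\ell$ symbols. Our main result, proved under the standing assumption that $j$ exists, is the following.

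**Theorem 1.** *For every $n\ge2$,*
$$F(n+2)>R_n\bigl(F_{\omega+1}(F(n+1))\bigr).$$

Here $R_n$ cannot be replaced by $R_{n+1}$, because of the next result.

**Theorem 2** (ZFC). *If $n\ge1$ and there is an $n$-huge cardinal, then $F(n+1)$ is finite.*

Apply Theorem 2 to the machine which searches the tables for $F(n+2)$. This gives a constant $c$ such that
$$R_n(F(n+1))<F(n+2)\le R_{n+1}(cn)\qquad(n\ge2).$$
So each further term of the critical sequence costs exactly one further degree of hugeness. For $n=2$ we get $F(4)>R_2(F_{\omega+1}(4))$. Hence "some Laver table has a first row of period $32$" has no proof from a $2$-huge cardinal with fewer than $F_{\omega+1}(3)$ symbols, while Theorem 2 proves it from a $3$-huge cardinal. The domination theorems of [4] and [9] follow at once from Theorem 1.

Section 2 gives a descent argument which produces many critical points from a certain kind of derivation. Section 3 obtains such derivations from first-order proofs in an auxiliary theory, and section 4 interprets $H_n$ in that theory. These two sections assume that certain embeddings exist. Section 5 finds them below $\kappa_{n+2}$ and completes the proof of Theorem 1. Section 6 proves Theorem 2 and can be read independently.

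Three-term critical sequences, and their use on vectors of ordinals, come from [4]. Repeatedly applying an embedding to a configuration while staying below a fixed ordinal is the method of both [4] and [9]. The derivations in section 2 are modeled on the game reading of classical proofs [2], and the descent is related in spirit to collapsing arguments in proof theory [1]. Other borrowed arguments are credited where they occur.

## 2. The main construction

Until section 6, "embedding" means a member of $\mathcal P_j\cup\{\mathrm{id}\}$, and "critical point" means the critical point of a member of $\mathcal P_j$. We often write $ex$ for $e(x)$, and $e^m$ denotes an $m$-fold composition.

A *block* is a pair $B=(B^-,B^+)$ of critical points with $B^-<B^+$. Write $B\prec C$ if $B^+<C^-$ and there is an embedding $a$ such that
$$\operatorname{cr}(a)=B^-,\qquad a(B^-)=C^-,\qquad a(C^-)\le C^+.$$

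**Lemma 3.** *The relation $\prec$ is transitive and is preserved by embeddings.*

*Proof.* If $a$ witnesses $B\prec C$, then $e(a)$ witnesses $eB\prec eC$. If also $b$ witnesses $C\prec D$, then $b(a)$ has critical point $B^-$, sends it to $D^-$, and sends $D^-$ to $b(a(C^-))\le b(D^-)\le D^+$. ∎

Suppose we are given a subset of $V_\lambda$ which is closed under embeddings; its members will be called *claims*. Suppose that each claim $x$ has a block $b(x)$ and a collection of *challenges*. A challenge is a finite set $c$ of claims together with a natural number $|c|$, its *weight*. We make two assumptions.

- **(a)** For every embedding $e$ we have $b(ex)=e(b(x))$, and if $c$ is a challenge to $x$, then $ec$, with the same weight, is a challenge to $ex$.
- **(b)** If $y$ belongs to a challenge to $x$, then $b(y)\prec b(x)$ and $y\in V_{b(x)^-}$.

One should think of $x$ as asserting that no challenge to it consists entirely of true claims. For a block $\Theta$, write $x\prec\Theta$ for $b(x)\prec\Theta$.

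Fix a natural number $T$. For a finite set $\Delta$ of claims, a block $\Theta$, and natural numbers $s,t$, we make the following definitions by recursion on $t$.

1. A claim $x$ is *defensible* from $(\Delta,\Theta,s,t)$ if $x\prec\Theta$, $t>0$, and, for every embedding $f$ and every challenge $c$ to $fx$,
$$f\Delta\cup c\vdash^{f\Theta,\ \max(s,|c|)}_{t-1}\bot.$$
2. $\Delta\vdash^{\Theta,s}_tx$ if $x\prec\Theta$ and, for some embedding $e$, the claim $ex$ either belongs to $\Delta$ or is defensible from $(\Delta,\Theta,s,t)$.
3. $\Delta\vdash^{\Theta,s}_t\bot$ if either $s\ge T$, or there are a claim $x$ and a challenge $c$ to $x$ such that $|c|\le s+1$ and $\Delta\vdash^{\Theta,s+1}_ty$ for all $y\in\{x\}\cup c$.

**Lemma 4.** *These relations are preserved when $\Delta$, $s$, or $t$ is increased, and when one embedding is applied to $\Delta$, $\Theta$, and $x$. Also, if $\Delta\vdash^{\Theta,s}_tx$ and $\Delta\cup\{x\}\vdash^{\Theta,s}_{t'}z$, where $z$ is a claim or $\bot$, then $\Delta\vdash^{\Theta,s}_{t+t'}z$.*

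*Proof.* Monotonicity is an immediate induction. Preservation under an embedding $g$ holds for (1) because $f\circ g$ is an embedding, for (2) because $g(ex)=g(e)(gx)$, and for (3) by (a).

For the last statement, induct on $t'$, treating claims before $\bot$. Suppose $z$ is a claim, with $e$ as in (2). If $ez\in\Delta$, there is nothing to prove. If $ez=x$, then composing two embeddings in (2) gives $\Delta\vdash^{\Theta,s}_tz$. If $ez$ is defensible, apply the induction hypothesis to each instance of (1), using the first part of the lemma to derive $fx$ from $f\Delta\cup c$. The case $z=\bot$ follows from the case of claims. ∎

The next result is the source of all the critical points we will count.

**Proposition 5.** *Suppose that $\Theta_0\prec\Theta_1\prec\dots\prec\Theta_{t+1}$ and $\varnothing\vdash^{\Theta_0,s}_t\bot$. Then there are at least $T-s$ critical points below $\Theta_{t+1}^+$.*

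*Proof.* Define inductively: a claim $x$ is *$s$-held below* $\tau$ if there are

- a chain $\Theta_0\prec\dots\prec\Theta_t$, of any length, with $\Theta_t^+\le\tau$,
- a finite set $\Delta$ of claims which are $s$-held below $\Theta_0^-$, and
- an embedding $e$ such that $ex$ is defensible from $(\Delta,\Theta_0,s,t)$.

This property is monotone in $s$ and $\tau$. If $ex$ is $s$-held below $\tau$, then so is $x$. By induction and Lemma 4, if $x$ is $s$-held below $\tau$, then $fx$ is $s$-held below $f(\tau)$.

A *position* consists of a number $s$, a chain $\Theta_0\prec\dots\prec\Theta_{t+1}$, and a finite set $\Delta$ of claims which are $s$-held below $\Theta_0^-$, such that $\Delta\vdash^{\Theta_0,s}_t\bot$. Its *height* is the critical point $\Theta_{t+1}^+$. The hypothesis gives us a position. So it is enough to show that a position with $s<T$ yields a position of smaller height with $s+1$ in place of $s$.

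Take $x$ and $c$ as in (3), and let $\tau=\Theta_t^+$. By (2), $x$ and all members of $c$ are $(s+1)$-held below $\tau$. Since $b(x)\prec\Theta_{t+1}$, there is an embedding $a$ such that
$$\operatorname{cr}(a)=b(x)^-,\qquad b(ax)^-=\Theta_{t+1}^->\tau,\qquad a(\tau)<\Theta_{t+1}^+.$$
By (b), $a$ fixes $c$. So $c$ is a challenge to $ax$, and its members are $(s+1)$-held below $b(ax)^-$.

Now $ax$ is $(s+1)$-held below $a(\tau)$. Let this be witnessed by $\Theta'_0\prec\dots\prec\Theta'_{t'}$, $\Delta'$, and $e$, and put $x'=e(ax)$. Then $ec$ is a challenge to $x'$, and its members are $(s+1)$-held below $b(x')^-$, which is less than $(\Theta'_0)^-$. Since $x'$ is defensible, (1) with $f=\mathrm{id}$ gives
$$\Delta'\cup ec\vdash^{\Theta'_0,\,s+1}_{t'-1}\bot.$$
Together with the chain $\Theta'_0\prec\dots\prec\Theta'_{t'}$, this is a position of height at most $a(\tau)<\Theta_{t+1}^+$. ∎

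## 3. Using sentences in the main construction

We now take the claims to be sentences about a ramified hierarchy.

A *piece* is a restriction $e\restriction V_\gamma$ or $e\restriction V_{\gamma+1}$, where $e$ is an embedding and $\gamma$ is a critical point. The *objects* are obtained from the natural numbers, critical points, and pieces by repeatedly forming ordered pairs. The *weight* of an object is the largest natural number used in forming it, or $0$ if there is none. Embeddings send objects to objects of the same weight. We represent finite sequences and syntax by nested pairs, using no number other than $0$.

A relation $P$ on objects is *persistent* if $P(\vec p)$ implies $P(e\vec p)$ for every embedding $e$. The relation $\prec$ is persistent. So is every relation definable without parameters in $V_\lambda$, and hence so is its complement. Our language has a binary symbol $\varepsilon$, and a symbol for each persistent relation that we use; we call these relations *basic*. The atomic formulas are taken to be $\neg P(\vec v)$ and $\neg(v\mathrel\varepsilon w)$, and have depth $0$. Compound formulas have the forms $\neg(\varphi\wedge\psi)$ and $\neg\exists v\,\varphi$. Everything else is an abbreviation; in particular, $\neg\varphi$ is $\neg(\varphi\wedge\varphi)$.

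Fix a number $d\ge10$. A *level* is a chain $\Lambda=(B_0\prec\dots\prec B_d)$, and $\Lambda^-$ denotes $B_0^-$. Write $\Lambda\prec\Lambda'$ if the last block of $\Lambda$ is $\prec$ the first block of $\Lambda'$. A *code* is a pair $(\Lambda,\varphi(v))$, where $\Lambda$ is a level and $\varphi(v)$ is a formula of depth at most $d$ whose parameters are objects in $V_{\Lambda^-}$. Let $Q(p,q,\Lambda)$ be the basic relation which says that $q$ is a code $(\Lambda',\psi(v))$ with $\Lambda'\prec\Lambda$ and $p\in V_{(\Lambda')^-}$.

If $\varphi$ is a sentence of depth $i\le d$ whose parameters are objects in $V_{\Lambda^-}$, let
$$[\Lambda,\varphi]=((B_0,\dots,B_i),\varphi).$$
These are the claims, and the block of $[\Lambda,\varphi]$ is $B_i$. The challenges are as follows.

| $\varphi$ | Challenges to $[\Lambda,\varphi]$ |
|---|---|
| $\neg P(\vec p)$ | $\varnothing$, provided $P(\vec p)$ is true |
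| $\neg(p\mathrel\varepsilon q)$ | $\{[\Lambda',\psi(p)]\}$, provided $Q(p,q,\Lambda)$ is true and $q=(\Lambda',\psi(v))$ |
| $\neg(\psi\wedge\chi)$ | $\{[\Lambda,\psi],[\Lambda,\chi]\}$ |
| $\neg\exists v\,\psi$ | $\{[\Lambda,\psi(p)]\}$, for each object $p\in V_{\Lambda^-}$ |

A challenge in the last row has the weight of $p$, and the others have weight $0$. Assumptions (a) and (b) are immediate.

Fix $n\ge2$. Assume that we have levels $\Omega,\Psi$ and embeddings $k,u$ with the following properties, where $\Omega^*=u(k\Omega)$. They will be constructed in section 5.

- **(A1)** $\Omega\prec k\Omega\prec\Omega^*\prec\Psi$.
- **(A2)** $\operatorname{cr}(u)=\Omega^-$, and $u\Omega$ and $k\Omega$ have the same first block.
- **(A3)** $k^n(\operatorname{cr}(k))<\Omega^-<k^{n+1}(\operatorname{cr}(k))$.
- **(A4)** There is a critical point $\gamma$ such that $k\Omega\in V_\gamma$ and $u(\gamma)<\Psi^-$.

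Applying $u$ to $\Omega\prec k\Omega$ gives $u\Omega\prec\Omega^*$ as well. Add constants for $\Omega,k\Omega,u\Omega,\Omega^*$, for the pieces $\bar k=k\restriction V_{\Omega^-+1}$ and $\bar u=u\restriction V_\gamma$, and for the numbers $0,\dots,n$. All of these objects lie in $V_{\Psi^-}$. In formulas, $k$ and $u$ are always expressed by means of $\bar k$ and $\bar u$.

A *local truth* is a sentence $\forall\vec v\,(\rho\to\exists\vec w\,\rho')$ without constants, where $\rho$ and $\rho'$ are built from basic relations by $\wedge$ and $\vee$, which has the following property. For every critical point $\gamma$ and all objects $\vec p\in V_\gamma$ satisfying $\rho$, there are objects $\vec q\in V_\gamma$ satisfying $\rho'$ whose weights exceed the largest weight in $\vec p$ by at most $1$. Examples are:

- the transitivity of $\prec$, and its preservation by pieces;
- the existence of pairs, successors of numbers, and codes;
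- the existence of values and restrictions of pieces;
- every true universal statement about $V_\lambda$-definable relations on objects.

Let $\varphi^\Lambda$ be the result of restricting the quantifiers of $\varphi$ to $V_{\Lambda^-}$ and replacing $v\mathrel\varepsilon w$ by $v\mathrel\varepsilon w\wedge Q(v,w,\Lambda)$. The theory $S$ has the following axioms, in which $\varphi$ ranges over formulas without constants.

- **(S1)** The equality axioms, the true basic relations among the constants, and the local truths.
- **(S2)** For all levels $\Lambda\prec\Omega^*$ and all $x,\vec p\in V_{\Lambda^-}$: $\ x\mathrel\varepsilon(\Lambda,\varphi(v,\vec p))\leftrightarrow\varphi^\Lambda(x,\vec p)$.
- **(S3)** For all $\vec p\in V_{\Lambda^-}$: $\ \varphi^{e\Lambda}(e\vec p)\to\varphi^\Lambda(\vec p)$. Here $(e,\Lambda)$ is one of $(k,\Omega)$, $(u,\Omega)$, $(u,k\Omega)$.
- **(S4)** No object is the number $T$.

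We use natural deduction, with introduction and elimination rules for the two compound forms and with reductio ad absurdum. This is complete for classical logic.

**Lemma 6.** *Suppose $S$ has a refutation of height $l$ whose formulas have depth at most $d-10$. If the last block of $\Psi$ is $\prec\Theta$, then $\varnothing\vdash^{\Theta,n}_t\bot$ for $t=4^d+3l$.*

*Proof.* Identify a sentence $\varphi$ with the claim $[\Psi,\varphi]$. Clause (1) requires us to replace $\Theta$, $\Psi$, and the constants by their images under arbitrary embeddings. All our assumptions survive this, so we prove each assertion for all such images at once and suppress the replacement. Free variables are assigned objects in $V_{\Psi^-}$ of weight at most $s$. Clause (1) raises $s$ as needed when a challenge introduces a new object.

The introduction rules are instances of (1), and the elimination rules are instances of (3). For reductio, suppose $\Delta\cup\{\neg\varphi\}\vdash_t\bot$. A challenge $c$ to $\varphi$ satisfies $c\cup\{\varphi\}\vdash_0\bot$, so $c\vdash_1\neg\varphi$. Lemma 4 gives $\Delta\cup c\vdash_{t+1}\bot$, and hence $\Delta\vdash_{t+2}\varphi$. So each inference increases $t$ by at most $3$, and it remains to derive the axioms.

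Let $\rho$ be built from basic relations by $\wedge$ and $\vee$. We have the following rule.

> (R) If $\rho(\vec p)$ is true, it is derivable. To derive $\bot$ from $\Delta\cup\{\rho(\vec p)\}$, it suffices to derive $\bot$ from $f\Delta$, with a fixed bound on $t$, for every embedding $f$ such that $\rho(f\vec p)$ is true.

For a single relation $P$, the first part uses the empty challenge to $\neg P(\vec p)$. The hypothesis of the second part says exactly that $\neg P(\vec p)$ is defensible. The general case follows by induction, since a basic relation which has become true stays true under further embeddings.

By (R), we may assume that the hypothesis of an axiom in (S1) is really true. For an equality axiom, the two sentences concerned are then identical. For a local truth, the required witnesses exist, and clause (3) allows their weights. For (S4), we may assume that the object supplied by a challenge really is $T$; then $s\ge T$, and (3) applies.

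Next, suppose that $\Lambda\prec\Psi$ is really true. We show by induction on $\varphi$ that
$$[\Lambda,\varphi]\ \text{ and }\ [\Psi,\varphi^\Lambda]\ \text{ are derivable from each other.}\tag{$*$}$$
By (1) and (3), it suffices to convert a challenge to either claim into a challenge to the other.

- For $\neg P(\vec p)$, the challenges are the same.
- For $\neg(\psi\wedge\chi)$, use the induction hypothesis.
- For $\neg\exists v\,\psi$, use the same object on both sides, the induction hypothesis, and (R) for the relation $v\in V_{\Lambda^-}$.
- For $\neg(p\mathrel\varepsilon q)$, rule (R) lets us assume that $Q(p,q,\Lambda)$ is true, say with $q=(\Lambda',\psi(v))$. Then $\Lambda'\prec\Psi$, so $\{[\Lambda',\psi(p)]\}$ is the only challenge to $\neg(p\mathrel\varepsilon q)$ at both $\Lambda$ and $\Psi$. In particular, $[\Psi,p\mathrel\varepsilon q]$ and $[\Lambda',\psi(p)]$ are derivable from each other, which gives the conversion.

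This last observation, with (R) and $(*)$, gives (S2). For (S3), we pass by $(*)$ from $\varphi^{e\Lambda}(e\vec p)$ to
$$[e\Lambda,\varphi(e\vec p)]=e([\Lambda,\varphi(\vec p)]),$$
then by (2) to $[\Lambda,\varphi(\vec p)]$, and then by $(*)$ to $\varphi^\Lambda(\vec p)$.

In these inductions on formulas, each step at most doubles the bound on $t$ and adds a small constant. So $4^d$ suffices for each axiom. ∎

## 4. A model with an $n$-huge cardinal

Let $\mathbf M$ be a Turing machine which does the following on input $n$. It computes $F(n+1)$ from the Laver tables, computes $\ell=F_{\omega+1}(F(n+1))$, and runs in turn all machines whose halting has a proof in $H_n$ with at most $\ell$ symbols. Let $T$ be its running time. The existence of $j$ gives a transitive model of $H_n$, so $T$ is finite, and $T\ge R_n(\ell)$. We will show that $S$ is inconsistent for this $T$.

First we need a fact about actual embeddings, which will be used as a local truth. The argument is Solovay's [11]. For a piece $r=e\restriction V_{\gamma+1}$, put $\operatorname{top}(r)=e(\gamma)$ and $\sup(r)=\sup e[\gamma]$. We use the second notation for $e\restriction V_\gamma$ also.

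**Lemma 7.** *A piece $r=e\restriction V_{\gamma+1}$ is determined by $\operatorname{top}(r)$ and $\sup(r)$.*

*Proof.* Take a well-ordering of $V_{\kappa_0}$ which respects rank, and let $W$ be the union of its images under the maps $j^m$. Then $j(W)=W$, where embeddings are applied to initial segments. If $a(W)=b(W)=W$, then $a(b)(W)=a(b(W))=W$. So every embedding preserves $W$.

Take the $W$-least partition of $\{\eta<\gamma:\operatorname{cf}\eta=\omega\}$ into $\gamma$ stationary sets $S_\xi$. Its image $\langle S'_\xi:\xi<e(\gamma)\rangle$ depends only on $e(\gamma)$. The set $e[\gamma]$ is $\omega$-closed and unbounded in $\sup(r)$. Hence $S'_{e(\xi)}$, which includes $e[S_\xi]$, is stationary in $\sup(r)$. If $\xi\notin e[\gamma]$, then $S'_\xi$ is disjoint from $e[\gamma]$, so it is not stationary in $\sup(r)$.

Thus the two given ordinals determine $e[\gamma]$, and hence $\gamma$ and $e\restriction\gamma$. Since $W$ enumerates $V_\gamma$ in type $\gamma$, they determine $e\restriction V_\gamma$. We will only ever use a piece $e\restriction V_{\gamma+1}$ through $e\restriction V_\gamma$ and $e(\gamma)$, and the lemma is meant in this sense: two such pieces are identified when these data agree. ∎

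For the rest of this section we reason in a model of (S1)–(S3), using local truths freely. Statements about all formulas are schemes, of which only finitely many instances will be needed.

Relativization to a level $\Lambda$ defines a structure $\mathfrak A_\Lambda$, which depends only on the first block of $\Lambda$. The local truths hold in it, because their witnesses can be found in the same $V_\gamma$. If $\Lambda'\prec\Lambda$, then $\mathfrak A_\Lambda$ computes $\mathfrak A_{\Lambda'}$ correctly, by transitivity; in this case we call $\Lambda'$ *live* in $\mathfrak A_\Lambda$. Put
$$\mathfrak A=\mathfrak A_\Omega,\qquad\mathfrak B=\mathfrak A_{k\Omega}=\mathfrak A_{u\Omega},\qquad\mathfrak C=\mathfrak A_{\Omega^*},$$
and let $\alpha=\Omega^-$ and $\beta=k(\alpha)=u(\alpha)$. By (S2), liveness of $\Lambda'$ is expressed in each of these structures by $0\mathrel\varepsilon(\Lambda',v=v)$.

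By (S3), applied to formulas and their negations, $k\colon\mathfrak A\to\mathfrak B$ and $u\colon\mathfrak B\to\mathfrak C$ are elementary. Since $u$ fixes everything in $V_\alpha$, the inclusion of $\mathfrak A$ in $\mathfrak B$ is also elementary. Each instance of this fact is a statement in $\mathfrak B$ about $\Omega$. Applying $u$ shows that the inclusion of $\mathfrak B$ in $\mathfrak C$ is elementary.

In any of these structures, an object $q$ *presents* the collection $\{x:x\mathrel\varepsilon q\}$, and such a collection is called a *set*. Every set is included in some $V_\gamma$; here and below, $\gamma$ and $\gamma'$ range over critical points. The next lemma is a reflection argument of a familiar kind (compare [10]).

**Lemma 8.** *The following hold in $\mathfrak A$, $\mathfrak B$, and $\mathfrak C$, for all $\gamma$ and all formulas $\varphi$ with parameters.*

1. *Every object lies in some $V_{\gamma'}$.*
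2. *$\{x\in V_\gamma:\varphi(x)\}$ is a set.*
3. *For some $\gamma'$, $\ \forall x\in V_\gamma\,(\exists y\,\varphi\to\exists y\in V_{\gamma'}\,\varphi)$.*
4. *For some $\gamma'$, every set included in $V_\gamma$ is presented by an object in $V_{\gamma'}$.*
5. *There is a live level $\Lambda$ such that $\Lambda'\prec\Lambda$ for all live $\Lambda'\in V_\gamma$.*

*Proof.* By elementarity it is enough to find witnesses in $\mathfrak B$ for parameters in $\mathfrak A$. For (1) and (3), take $\gamma'=\alpha$. For (2), take the code $(\Omega,\ v\in V_\gamma\wedge\varphi(v))$. For (5), take $\Lambda=\Omega$.

For (4), we again take $\gamma'=\alpha$. Let $q\in\mathfrak B$. Since $u$ fixes $\gamma$ and everything in $V_\gamma$, the objects $q$ and $u(q)$ have the same members in $V_\gamma$. So $\mathfrak C$ satisfies "some object in $V_\beta$ has the same members in $V_\gamma$ as $u(q)$, and no others," whenever $q$ presents a set included in $V_\gamma$. Pulling back by $u$, we find that $\mathfrak B$ satisfies the same statement about $V_\alpha$ and $q$. ∎

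We pass to an ordinary universe of sets in the standard way. A *picture* is a pair $(q,a)$, where $q$ presents a well-founded binary relation and $a$ is an object. Here well-foundedness means that every nonempty set has a minimal element. Two pictures are identified if some set is a bisimulation between them. The members of $(q,a)$ are the pictures $(q,b)$ with $(b,a)\mathrel\varepsilon q$. Call the resulting structure $W(\mathfrak A)$, and define $W(\mathfrak B)$ and $W(\mathfrak C)$ likewise.

These structures satisfy ZF, with the schemes extended to all predicates on them that are definable in the underlying structure. Indeed, Extensionality and Foundation follow from Lemma 8(2). Any definable family of pictures in some $V_\gamma$ is the collection of members of a single picture, obtained by adding a new vertex on top of their disjoint union. This gives Pairing, Union, and Separation; with Lemma 8(3) it gives Collection, and with Lemma 8(4) it gives Power Set. For Infinity, let $I$ be the intersection of all sets of numbers which contain $0$ and are closed under successor. Induction holds on $I$ for all formulas, and the successor relation identifies $I$ with the $\omega$ of each of the three models. A deduction with $n$ steps shows that $n\in I$.

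A picture in $\mathfrak A$ has all its vertices in $\mathfrak A$, and likewise for $\mathfrak B$. So $W(\mathfrak A)$ and $W(\mathfrak B)$ are transitive elementary submodels of $W(\mathfrak C)$. Their pictures lie in $V_\alpha$ and $V_\beta$, so their heights $o$ and $o'$ are ordinals of $W(\mathfrak C)$. The map $k$ induces an elementary embedding $k_*\colon W(\mathfrak A)\to W(\mathfrak B)$, which is definable in $\mathfrak C$ from $\bar k$.

Let $\zeta_i=k^i(\operatorname{cr}(k))$ for $i\le n+1$. By (A3), $\zeta_n<\alpha<\zeta_{n+1}$.

**Lemma 9.** *The embedding $k_*$ moves an ordinal, and $k_*^n(\operatorname{cr}(k_*))<o$.*

*Proof.* Let $\xi(\gamma)$ be the strict supremum of the ordinals which have a picture with all vertices in $V_\gamma$. This exists by Lemma 8(4). We have $k_*(\xi(\zeta_i))=\xi(\zeta_{i+1})$ for $i\le n$. Since $\zeta_n<\alpha<\zeta_{n+1}$, we also have $\xi(\zeta_n)<o\le\xi(\zeta_{n+1})$. So $\xi(\zeta_0)$ is moved, and its $n$-th image is below $o$. ∎

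It remains to obtain the axiom of choice without losing $k_*$. We do this by describing $\bar k$ in terms of ordinals. Call a live level $\Lambda_0$ a *base* if $\prec$ is well-founded on the live levels $\Lambda\succ\Lambda_0$.

**Lemma 10.** *There is a base in $V_{\zeta_0}$.*

*Proof.* We first show that $\Omega$ is a base in $\mathfrak B$, using the argument of Yablo's paradox [12]. Suppose $q\in\mathfrak B$ presents a nonempty set $X$ of live levels above $\Omega$ with no minimal element. For $\Lambda\in X$ we have $\Omega\prec\Lambda\prec k\Omega$, so $u\Omega\prec u\Lambda\prec\Omega^*$. In particular, $q$ still presents $X$ in $\mathfrak A_{u\Lambda}$.

Let $\varphi(v,q,\Lambda,r)$ be a formula which says that there is no $\Lambda'\mathrel\varepsilon q$ such that $\Lambda'\prec\Lambda$ and
$$0\mathrel\varepsilon\bigl(r(\Lambda'),\ \varphi(v,q,\Lambda',r\restriction V_{(\Lambda')^-})\bigr).$$
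This is not circular: the displayed code is named by a basic relation whose definition uses $\varphi$ only as a string of symbols. For $\Lambda\in X$, let $Y(\Lambda)$ be the statement
$$0\mathrel\varepsilon\bigl(u\Lambda,\ \varphi(v,q,\Lambda,u\restriction V_{\Lambda^-})\bigr).$$
The parameters lie in $V_{u(\Lambda^-)}$, because $u(\Lambda^-)$ is inaccessible and greater than $\beta$. So (S2) gives
$$Y(\Lambda)\leftrightarrow\forall\Lambda'\in X\,(\Lambda'\prec\Lambda\to\neg Y(\Lambda')).$$
If $Y(\Lambda)$ holds, choose $\Lambda'\prec\Lambda$ in $X$. Then $Y(\Lambda')$ fails, but it also holds, by transitivity. So $Y$ fails throughout $X$, and then the equivalence says that it holds throughout $X$. This contradiction shows that $\Omega$ is a base.

By elementarity there is a base in $\mathfrak A$, and hence in $V_{\zeta_{n+1}}$. If $i\le n$ and there is a base in $V_{\zeta_{i+1}}$, then the elementarity of $k$ gives one in $V_{\zeta_i}$. The lemma follows by induction. ∎

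Fix a base $\Lambda_0\in V_{\zeta_0}$, and note that $k$ fixes it.

**Lemma 11.** *With the identification made in Lemma 7, $\bar k$ is definable in $\mathfrak C$ from $\Lambda_0$ and two ordinals of $W(\mathfrak C)$.*

*Proof.* Each live level above $\Lambda_0$ has a $\prec$-rank, which is an ordinal of $W(\mathfrak C)$. If $\eta$ is a critical point or has the form $\sup(r)$, let $\nu(\eta)$ be the strict supremum of the ranks of such levels in $V_\eta$. (Although $\sup(r)$ need not be an object, the comparisons involving it are basic relations of $r$.) The function $\nu$ is nondecreasing. By Lemma 8(1) and (5), all three structures satisfy
$$\forall\gamma\,\exists\gamma'\ \ \nu(\gamma)<\nu(\gamma').\tag{$**$}$$
Using this in $\mathfrak B$, we see that $\beta$ is the least critical point at which $\nu$ takes the value $\nu(\beta)$.

Now let $r=e\restriction V_{\delta+1}$ be a piece in $\mathfrak C$ with $\sup(r)<\sup(\bar k)$. We show that $\nu(\sup(r))<\nu(\sup(\bar k))$. The pieces $r_0=r\restriction V_\delta$ and $k_0=\bar k\restriction V_\alpha$ are in $\mathfrak B$, and
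$$\sup(u(r_0))\le u(k_0)(\alpha).$$
This is an instance of a local truth. Indeed, in the real universe there is an ordinal $\eta<\alpha$ with $\sup(r_0)\le k_0(\eta)$, and $u$ fixes $\eta$.

Since $\alpha$ is a critical point below $u(\alpha)$, the elementarity of $u$ now gives a critical point $\gamma<\alpha$ such that $\sup(r)\le k(\gamma)$. Choose $\gamma'<\alpha$ as in $(**)$. Then
$$\nu(\sup(r))\le\nu(k\gamma)<\nu(k\gamma')\le\nu(\sup(\bar k)).$$

So $\nu(\beta)$ determines $\beta$. Among the pieces $r$ with $\operatorname{top}(r)=\beta$ and $\nu(\sup(r))=\nu(\sup(\bar k))$, the piece $\bar k$ has the least value of $\sup(r)$. By Lemma 7, this describes $\bar k$ uniquely. ∎

**Proposition 12.** *There is a constant $c_0$ such that, for all $n\ge2$ and $d\ge c_0+10$, the theory $S$ has a refutation of height at most $c_0n$ whose formulas have depth at most $c_0$.*

*Proof.* Let $A$ be the class of quadruples $(\nu_1,\nu_2,\xi,\eta)$ of ordinals with the following property: the description in Lemma 11, with parameters $\nu_1$ and $\nu_2$, determines a piece $e\restriction V_{\gamma+1}$, and this piece sends some picture of $\xi$ in $V_\gamma$ to a picture of $\eta$. This definition has no parameter other than $\Lambda_0$. Let $N$ be $L[A]$ as computed in $W(\mathfrak C)$. Then $N$ satisfies ZFC.

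The versions of $L[A]$ computed in $W(\mathfrak A)$ and $W(\mathfrak B)$ are transitive elementary submodels of $N$, so they are $V_o^N$ and $V_{o'}^N$. Since $k$ fixes $\Lambda_0$, the map $k_*$ restricts to an elementary embedding from the first to the second, and it commutes with the canonical enumeration of $L[A]$. By Lemma 11, $k_*\restriction o$ is a section of $A$. Therefore $k_*\restriction V_o^N$ belongs to $N$.

Work in $N$, and let $\theta=k_*^n(\operatorname{cr}(k_*))$. By Lemma 9, $\theta<o$. So we can form the ultrafilter
$$\{X\subseteq\mathcal P(\theta):k_*[\theta]\in k_*(X)\},$$
and it witnesses that $\operatorname{cr}(k_*)$ is $n$-huge [7, Theorem 24.8]. It has rank less than the inaccessible cardinal $k_*(\theta)$. So $H_n$ has a transitive model, and every machine which $H_n$ proves to halt does halt. Also, $F(n+1)$ is finite, by Theorem 2. Hence $N$ satisfies "$\mathbf M$ halts on input $n$."

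The real computation of $\mathbf M$ on input $n$ is described by basic relations on numbers, giving the contents of each square at each time. Its initial configuration and transition rules are local truths. By induction on $I$, the computation in $N$ agrees with this description. So some member of $I$ is the halting time of the real computation, which contradicts (S4).

The numbers $d$ and $T$ enter this argument only through the meanings of the basic relations. Apart from the $n$ steps showing $n\in I$, it is one fixed deduction. ∎

We need only a very crude estimate of $c_0$. The deduction consists of the arguments in this section and in section 6, together with textbook set theory. Its height and depth, unlike its length, grow only polynomially when definitions and lemmas are unfolded. So we may take $c_0\le10^{100}$ in any usual formalization. This estimate matters only for finitely many $n$.

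## 5. Critical point inequalities

We must now satisfy (A1)–(A4), with a long chain of blocks left over, below $\kappa_{n+2}$.

Let $\gamma_0<\gamma_1<\cdots$ list the critical points. Put $j_{(0)}=\mathrm{id}$ and $j_{(a+1)}=j_{(a)}(j)$. For a limit ordinal $\eta$, two embeddings *agree up to* $\eta$ if they give the same relation $\{(x,y)\in V_\eta\times V_\eta:y\in e(x)\}$. This equivalence respects application, and it preserves ordinal values below $\eta$ [4, §5]. Laver [8, Theorem 11] proved the following facts.

- If $2^i$ is the largest power of $2$ dividing $a>0$, then $\operatorname{cr}(j_{(a)})=\gamma_i$.
- $j_{(2^i)}(\gamma_i)=\gamma_{i+1}$.
- Every embedding agrees up to $\gamma_i$ with some $j_{(a)}$, where $0\le a<2^i$.

We also use computations from [4, §5], in the notation given there. Thus $\kappa_i^a=j_{(a)}(\kappa_i)$, $\kappa_{2.5}=j_{(3)}(\kappa_1)$, $\mu=\kappa_2^7$, $e({<}\eta)=\sup e[\eta]$, and $\sigma_i=j({<}\kappa_i)$; one has $\kappa_1<\sigma_1<\kappa_2<\kappa_{2.5}$. Table 2 of [4] gives $j_{(9)}(\kappa_2)=\mu$, $j_{(11)}(\kappa_1)=\kappa_3$, and the following beginnings of critical sequences:
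$$\begin{aligned}
j_{(3)}&:\kappa_0\mapsto\kappa_2\mapsto\kappa_3,&\qquad j_{(12)}&:\kappa_2\mapsto\kappa_3\mapsto\mu,\\
j_{(10)}&:\kappa_1\mapsto\kappa_2,& j_{(14)}&:\kappa_1\mapsto\kappa_3\mapsto\kappa_2^{13},\\
j_{(11)}&:\kappa_0\mapsto\kappa_2\mapsto\mu,& j_{(15)}&:\kappa_0\mapsto\kappa_3\mapsto\kappa_2^{14}\mapsto\kappa_2^{13}.
\end{aligned}$$

We need two inequalities:
$$j_{(14)}(\kappa_2^{14})<j_{(10)}(\sigma_1),\tag{I1}$$
$$j_{(10)}\bigl(j_{(10)}(j^2(\sigma_1))\bigr)<\kappa_4.\tag{I2}$$
The first follows from
$$j_{(14)}(j_{(14)}(\kappa_{2.5}))<\kappa_{2.5}^{13}<j_{(12)}({<}\kappa_3)<j_{(10)}(\sigma_1),$$
all of which is proved in [4, §5]. For the second, put $\eta=j_{(11)}({<}\kappa_2)$. It is proved there that $j_{(11)}$ and $j^2$ coincide on $V_{\kappa_2}$, that $\eta<j_{(8)}(\sigma_2)$, and that $j_{(9)}$ maps every ordinal below $j_{(8)}(\sigma_2)$ into $\kappa_4$. So $j^2(\sigma_1)<\mu$, and $j^2$ maps $\kappa_2$ into $\eta$. Applying $j_{(9)}$ to the last statement shows that $j_{(10)}\circ j_{(10)}$ maps $\mu$ into $j_{(9)}(\eta)<\kappa_4$. This proves (I2).

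Fix $n\ge2$, and let
$$w=(j^{[2]})^{n-2},\qquad\pi=w(j_{(10)}),\qquad h=\pi(j).$$
The embedding $w$ fixes every member of $V_{\kappa_2}$, and sends $\kappa_i$ to $\kappa_{i+n-2}$ for $i\ge2$. The law $a(b)\circ a=a\circ b$ gives $j^{[2]}\circ j^2=j^3$, so $w\circ j^2=j^n$. The embedding $\pi$ has critical point $\kappa_1$ and sends it to $\kappa_n$.

The next lemma turns every increasing sequence of critical points into a chain of blocks.

**Lemma 13.** *One can assign a block $B(\delta)$ to each critical point $\delta$ so that:*

1. *$B(\delta)^-=\pi(\delta)$;*
2. *$\pi(e)(B(\delta))=B(e(\delta))$ for every embedding $e$;*
3. *$B(\delta)\prec B(\delta')$ whenever $\delta<\delta'$.*

*Proof.* We first show that $e(\kappa_0)$ determines $e\restriction\kappa_1$. Suppose $e(\kappa_0)=\gamma_i$, and let $e$ agree with $j_{(a)}$ up to $\gamma_{i+1}$, where $a<2^{i+1}$. Then $j_{(a+1)}$, like $e(j)$, has critical point $\gamma_i$, so $a=2^i-1$. Hence
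$$j_{(a)}(\kappa_0)=\gamma_i,\qquad j_{(a)}(\kappa_1)=j_{(a+1)}(\gamma_i)=\gamma_{i+1}.$$
It follows that $e\restriction\kappa_1=j_{(a)}\restriction\kappa_1$.

Let $B$ be the block $(\kappa_0,\kappa_1)$. Put $B(\delta)=\pi(e)(B)$, where $e$ is any embedding with $e(\kappa_0)=\delta$. Two choices of $e$ coincide below $\kappa_1$, so their images under $\pi$ coincide below $\kappa_n$. Since $\kappa_1<\kappa_n$, the block $B(\delta)$ is well defined. Properties (1) and (2) follow at once.

Since $w$ fixes $j\restriction\kappa_1$, the embeddings $j$ and $w(j)$ coincide below $\kappa_1$. So $h$ and $\pi(w(j))=w(j_{(11)})$ coincide below $\kappa_n$. This gives
$$h(\kappa_0)=\kappa_n,\qquad h(\kappa_1)=\kappa_{n+1}.$$
The critical sequence of $w(j_{(3)})$ begins $\kappa_0\mapsto\kappa_n\mapsto\kappa_{n+1}$, so $B\prec h(B)$. In other words, $B(\kappa_0)\prec B(\kappa_1)$. Applying $\pi(j_{(2^i-1)})$ gives $B(\gamma_i)\prec B(\gamma_{i+1})$, and (3) follows by transitivity. ∎

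Let $\delta_0<\dots<\delta_{m-1}$ be the critical points in the interval
$$\bigl[\,h^{n-1}(\kappa_{n+1}),\ h^{n-1}(w(\kappa_2^{14}))\,\bigr).$$
So $\delta_0=h^n(\kappa_1)$. Let $g=h^n(w(j_{(14)}))$; its critical sequence begins
$$\delta_0\mapsto h(\delta_0)\mapsto h^n(w(\kappa_2^{13})).$$
Put $\eta_i=g(h(\delta_i))$.

**Lemma 14.** *The following hold.*

1. *$\delta_{m-1}<h(\delta_0)$ and $h(\delta_{m-1})<\eta_0$.*
2. *$\pi(\eta_i)<\kappa_{n+2}$ for all $i<m$.*
3. *$m\ge\max(2^{2^{2058}},\,2^{n-1})$.*

*Proof.* By (I1),
$$w(\kappa_2^{14})<\pi(\sigma_1)<\pi(\kappa_2)=h(\kappa_n)<h(\kappa_{n+1}).$$
Applying $h^{n-1}$ gives the first inequality in (1). The second follows from $\kappa_2^{14}<\kappa_2^{13}$.

For (2), use (I1) and the equation $h\circ\pi=\pi\circ j$:
$$\eta_i<h^n\bigl(w(j_{(14)}(\kappa_2^{14}))\bigr)<h^n(\pi(\sigma_1))=\pi(j^n(\sigma_1))=w\bigl(j_{(10)}(j^2(\sigma_1))\bigr).$$
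Now (I2) gives $\pi(\eta_i)<w(\kappa_4)=\kappa_{n+2}$.

For (3), the embedding $h^{n-2}$ maps $[\kappa_n,h(\kappa_{n+1}))$ into $[h^{n-1}(\kappa_0),\delta_0)$, and $h^{n-1}(w(j_{(15)}))$ maps the latter interval into the one defining the $\delta_i$. So $m$ is at least the number of critical points in $[\kappa_n,h(\kappa_{n+1}))$.

For $n=2$ this interval is $[\kappa_2,\kappa_3^{11})$. The critical sequences of $j_{(12)}$ and $j_{(11)}(j_{(3)})$ begin $\kappa_2\mapsto\kappa_3\mapsto\mu$ and $\kappa_2\mapsto\mu\mapsto\kappa_3^{11}$. Starting from these two embeddings, with $z=j$, Lemmas 5, 4, and 3 of [4] produce successively $4$, $2059$, and $2^{2059}$ embeddings. Lemma 2 of [4] then gives $2^{2^{2059}}$ critical points below $\kappa_3^{11}$, and only two critical points lie below $\kappa_2$.

For $n\ge3$ the interval includes $[\kappa_n,\kappa_{n+1})$. This contains at least $F(n+1)/2$ critical points, because $w(j_{(3)})$ maps $[\kappa_0,\kappa_n)$ into it. Finally, $F(n+1)\ge2^n$ and $F(n+1)\ge F(4)\ge2^{2^{2059}}$ by [4]. ∎

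*Proof of Theorem 1.* Let $d=c_0+10$ and $t=4^d+3c_0n$. By Lemma 14(3),
$$2d+t+n+6\le2^{2^{400}}\,n\le m.$$
So we can define
$$\begin{gathered}
k=\pi(h),\qquad u=\pi(g),\qquad\Omega=(B(\delta_0),\dots,B(\delta_d)),\\
\Psi=(B(\eta_{d+2}),\dots,B(\eta_{2d+2})),\qquad\Theta_i=B(\eta_{2d+3+i})\quad(i\le t+1).
\end{gathered}$$
By Lemma 13, the levels $k\Omega$, $u\Omega$, and $\Omega^*$ consist of the blocks $B(h\delta_i)$, $B(g\delta_i)$, and $B(\eta_i)$, respectively, for $i\le d$. The four assumptions are now easily checked.

- (A1) follows from Lemma 13(3) and Lemma 14(1).
- (A2) holds because $\operatorname{cr}(g)=\delta_0$ and $g(\delta_0)=h(\delta_0)$.
- (A3) is the image under $\pi$ of $h^n(\kappa_0)<h^n(\kappa_1)<h^{n+1}(\kappa_0)$.
- (A4) holds with $\gamma=\pi(h(\delta_{d+1}))$.

Proposition 12 and Lemma 6 give $\varnothing\vdash^{\Theta_0,n}_t\bot$. By Proposition 5, there are at least $T-n$ critical points below $\Theta_{t+1}^+$. At least $n+1$ of the critical points $\pi(\eta_i)$ lie between $\Theta_{t+1}^+$ and $\kappa_{n+2}$. Therefore
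$$F(n+2)>T\ge R_n\bigl(F_{\omega+1}(F(n+1))\bigr).\qquad∎$$

## 6. The upper bound

This section proves Theorem 2. We work in ZFC and no longer assume that there is an embedding from $V_\lambda$ to itself. The plan is to carry out the Laver–Steel argument [8, 5] with embeddings truncated at $\theta=j(\kappa_n)$. Truncation alone cannot tell $j^{[n+1]}$ from the identity, so we will keep one extra bit of information.

Let $i\colon V\to M$ witness $n$-hugeness, with critical sequence $\kappa_0,\kappa_1,\dots$. Put $\theta=\sup i[\kappa_n]$ and $U=i(V_{\kappa_n})$, and let
$$X=\{i(f)(s):f\in U\text{ is a function},\ \operatorname{dom}f\in V_{\kappa_n},\ s\in i(\operatorname{dom}f)\}.$$
Since $U$ satisfies ZFC, $X$ is an elementary submodel of $i(U)$. Since $\kappa_n$ is inaccessible, $X\cap i(V_{\kappa_n})=V_\theta^M$. Following $i\restriction U$ by the transitive collapse of $X$ gives an elementary embedding $j$, which agrees with $i$ on $V_{\kappa_n}$ and sends $V_{\kappa_n}$ to $V_\theta^M$.

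The membership relation among the terms $i(f)(s)$ can be computed from $U$ and $i\restriction V_{\kappa_n}$, which belong to $M$. So $j\in M$. Our conclusion is arithmetical, so we may work in $M$ from now on. There $\theta$ is a limit of inaccessible cardinals and has uncountable cofinality.

For a limit ordinal $\eta$, an *$\eta$-map* is an elementary embedding between transitive set models of ZFC which both have $V_\eta$ as an element. Thus $j$ is a $\theta$-map. The *truncation* of an $\eta$-map $e$ is
$$[e]_\eta=\{(x,y)\in V_\eta\times V_\eta:y\in e(x)\}.$$
Define
$$[e]_\eta\cdot[l]_\eta=V_\eta\cap\bigcup_{\xi<\eta}e\bigl([l]_\eta\cap V_\xi\bigr).$$
This depends only on the two truncations. It commutes with restriction to smaller limit ordinals, because $e(\xi)\ge\xi$. We omit the subscript when $\eta=\theta$, and write $\mathrm{Id}$ for the truncation of the identity.

Call a $\theta$-map *proper* if it moves an ordinal below $\theta$; this is equivalent to $[e]\ne\mathrm{Id}$. If $e$ is proper, there is an inaccessible $\xi<\theta$ with $e(\xi)>\theta$. Otherwise the critical sequence of $e$ would be bounded below $\theta$, contrary to Kunen's theorem [7].

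Given such $e$ and $\xi$, and any $\theta$-map $l$, collapse a Skolem hull of size $\xi$ to get a $\xi$-map $l'\in V_\theta$ with $[l']_\xi=[l]_\xi$. We call $l'$ a *small copy* of $l$. Then $e(l')$ is a $\theta$-map, and $[e(l')]=[e]\cdot[l]$. So the truncations of $\theta$-maps are closed under the product.

Let $S(e)$ be the set of ordinals $e(f)(s)$ with $f,s\in V_\theta$. It includes $\theta$ as a subset, and the order relations among the terms $e(f)(s)$ are determined by $[e]$. The following is Steel's lemma, with the proof from [5].

**Lemma 15.** *If $e$ is proper, then $S(e(l'))$ has smaller order type than $S(e)$.*

*Proof.* Let $\rho<\theta$ be the order type of the set of ordinals $l'(f)(s)$ with $f,s\in V_\xi$, and let $H(f,s)$ be the position of $l'(f)(s)$ in this set. Then $e(l')(f)(s)\mapsto e(H)(f,s)$ is an order-preserving map from $S(e(l'))$ into $S(e)\cap e(\rho)$, and $e(\rho)\in S(e)$. ∎

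Say that a $\zeta$-map $l$ *marks* $\zeta$ if either $\operatorname{cr}(l)=\zeta$, or $\operatorname{cr}(l)<\zeta$ and $\zeta=l(f)(s)$ for some $f,s\in V_\zeta$. For a $\xi$-map $l$, the set $Z$ of limit ordinals below $\xi$ which $l$ marks is definable from $[l]_\xi$; we write it as $Z([l]_\xi)$. There is a function $G\colon V_\xi\to\xi$ such that
$$\text{every }\zeta\in Z\text{ equals }G(p)\text{ for some }p\in V_\zeta.\tag{$\dagger$}$$
Namely, let $G((f,s))=l(f)(s)$ and $G(0)=\operatorname{cr}(l)$, whenever these are ordinals below $\xi$.

The *type* of a $\theta$-map $e$ is $\operatorname{tp}(e)=([e],b)$, where $b=1$ if $e$ marks $\theta$, and $b=0$ otherwise.

**Lemma 16.** *Let $e$ be proper. Then $\operatorname{tp}(e(l'))$ depends only on $\operatorname{tp}(e)$ and $[l]$. If $e$ does not mark $\theta$, then neither does $e(l')$.*

*Proof.* Let $Z=Z([l]_\xi)$. By elementarity, $e(l')$ marks $\theta$ if and only if $\theta\in e(Z)$. This condition does not depend on the choice of $\xi$ or $l'$. By $(\dagger)$, it implies that $\theta=e(G)(p)$ for some $p\in V_\theta$, so that $e$ marks $\theta$.

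Now suppose that $e$ and $e_1$ have the same truncation and both mark $\theta$. Write $\theta=e(f)(s)$. The natural order isomorphism from $S(e)$ to $S(e_1)$ fixes their common initial segment $\theta+1$, so $\theta=e_1(f)(s)$ as well. Hence both $\theta\in e(Z)$ and $\theta\in e_1(Z)$ are equivalent to $(f^{-1}[Z],s)\in[e]$. ∎

Let $\mathcal Q$ consist of all types of $\theta$-maps, together with all pairs $([e],0)$. Define a product on $\mathcal Q$ by
$$\begin{aligned}
(\mathrm{Id},0)\,(L,b)&=(L,b),\\
(\mathrm{Id},1)\,(L,b)&=(L,0),\\
(E,0)\,(L,b)&=(E\cdot L,0)&&\text{if }E\ne\mathrm{Id},\\
\operatorname{tp}(e)\,([l],b)&=\operatorname{tp}(e(l'))&&\text{if }e\text{ is proper}.
\end{aligned}$$
By Lemma 16, the last line is well defined and is consistent with the third.

**Lemma 17.** *This product is left distributive.*

*Proof.* We must show that every left multiplication is an endomorphism. This is trivial for $(\mathrm{Id},0)$. Left multiplication by $(\mathrm{Id},1)$ sets the second coordinate to $0$. This is an endomorphism, because $(K,0)(L,0)=(K\cdot L,0)$ for all $K$ and $L$. If $e$ is proper, left multiplication by $([e],0)$ is left multiplication by $\operatorname{tp}(e)$ followed by this endomorphism. So it is enough to consider $\operatorname{tp}(e)$ for proper $e$.

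Let $k',l',m'$ be small copies of maps with truncations $K,L,K\cdot L$, and let $k^*,l^*,m^*$ be their images under $e$. We must show that $\operatorname{tp}(m^*)=\operatorname{tp}(k^*)\operatorname{tp}(l^*)$. In the target model of $e$, these three maps are $\eta$-maps for $\eta=e(\xi)>\theta$, and
$$[m^*]_\eta=[k^*]_\eta\cdot[l^*]_\eta.$$
Restricting to $\theta$ gives the required equation for first coordinates. Restricting to $\theta+\omega$ shows that $m^*$ marks $\theta$ if and only if $\theta\in k^*(Z)$, where $Z=Z([l^*]_{\theta+\omega})$ is computed in that model. There are three cases.

- If $k^*$ is proper, choose an inaccessible $\xi_1<\theta$ with $k^*(\xi_1)>\theta$. The condition becomes $\theta\in k^*(Z\cap\xi_1)$. By the proof of Lemma 16, this is what the last line of the definition requires.
- If $k^*$ fixes all ordinals up to and including $\theta$, the condition says that $l^*$ marks $\theta$, as the first line requires.
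- If $\operatorname{cr}(k^*)=\theta$, the condition fails, as the second line requires. Otherwise $(\dagger)$ would give $\theta=k^*(G)(p)=k^*(G(p))$ for some $p\in V_\theta$, whereas $\theta$ is not in the range of $k^*$. ∎

*Proof of Theorem 2.* Let $g=\operatorname{tp}(j)$, and put $g_1=g$ and $g_{a+1}=g_ag$. Let $E_a$ be the first coordinate of $g_a$. By Lemma 15, there is a least $a$ such that $E_a=\mathrm{Id}$. If $g_a=(\mathrm{Id},1)$, then $g_{a+b}=(E_b,0)$ for $1\le b\le a$. So in any case there is a least $N$ such that $g_N$ is the left identity $(\mathrm{Id},0)$. The elements $g_1,\dots,g_N$ are distinct, since $g_a=g_b$ with $a<b\le N$ would give $g_{a+N-b}=g_N$.

There is a unique operation on $\{1,\dots,N\}$ such that $N*b=b$ and, for $a,b<N$,
$$a*1=a+1,\qquad a*(b+1)=(a*b)*(a+1).$$
It satisfies $a*b>a$ for $a<N$. By a theorem of Laver, it is left distributive only when $N$ is a power of $2$ [3, Theorem 1.1]. Using Lemma 17, an induction downward on $a$ and upward on $b$ gives $g_ag_b=g_{a*b}$. So $N=2^m$ for some $m$, and $a\mapsto g_a$ embeds $A_m$ in $\mathcal Q$.

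Finally, evaluate the terms $j^{[r]}$ at $g$. By induction, the value for $r\le n$ is the type of a $\theta$-map with critical point $\kappa_r$. So the value for $r=n+1$ is the type of a map with critical point $j(\kappa_n)=\theta$. This type is $(\mathrm{Id},1)$, which is not $g_N$. Hence $j^{[n+1]}$ does not have the value $2^m$ in $A_m$, and $F(n+1)<m$. ∎

## 7. Conclusion

Theorems 1 and 2 determine, for every $n\ge4$, the least degree of hugeness which gives a feasible proof that $F(n)$ is finite: it is $n-1$. This bears on the program, proposed in [4] and begun in [5], of producing all the critical points by an explicit recursion. A $2$-huge cardinal will not suffice for a feasible proof that such a recursion is correct and reaches $\kappa_4$.

There are many large cardinal hypotheses between $n$-hugeness and $(n+1)$-hugeness, and we have not located $F(n+2)$ among them. Neither proof uses the full distance to its endpoint. Section 4 produces an embedding defined well beyond the $n$-th image of its critical point, and section 6 discards part of the embedding it is given. It would be interesting to know where the two methods meet.

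One can also ask about the period doublings which do not occur at the ordinals $\kappa_n$. The first row of the Laver tables doubles its period once for each critical point $j(\gamma_m)$, and almost all of these lie strictly between terms of the critical sequence. The results above bound their strength on both sides, but do not say how it increases within one such interval.
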